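# The inviscid local limit of nonlocal conservation laws in every space dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the limit $\varepsilon\to0$ of $\partial_tu+\operatorname{div}(u\,V(\eta_\varepsilon*u))=0$ on $\mathbb R^d$, without viscosity. Under a sign condition on the divergence of the kernel, we prove global well-posedness and strong convergence to the Kruzhkov entropy solution, in every dimension and for merely bounded nonnegative data. For $BV$ data the error is $O(\sqrt{\varepsilon|\log\varepsilon|})$, and the exponent $1/2$ is optimal. For affine $V$ the sign condition is, up to a nondegeneracy assumption, equivalent to the maximum principle. The theorem covers a standard crowd model with a visual cone, and it realizes every smooth multidimensional flux as a local limit. For the one-dimensional traffic model we prove strong convergence of the averaged density for every monotone kernel and every monotone velocity.

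## 1. Introduction

Let $\eta\in L^1(\mathbb R^d;\mathbb R^N)$, $V:\mathbb R^N\to\mathbb R^d$ and $\eta_\varepsilon=\varepsilon^{-d}\eta(\cdot/\varepsilon)$. Consider
$$
\partial_tu_\varepsilon+\operatorname{div}\big(u_\varepsilon V(\eta_\varepsilon*u_\varepsilon)\big)=0,\qquad u_\varepsilon(0)=u_0. \tag{1}
$$
Put $\bar\eta=\int\eta$, $v(s)=V(s\bar\eta)$ and $f(s)=s\,v(s)$. The formal limit of (1) is
$$
\partial_tu+\operatorname{div}f(u)=0,\qquad u(0)=u_0. \tag{2}
$$
Amorim, R. Colombo and Teixeira [1] asked whether $u_\varepsilon$ converges to the entropy solution of (2).

### 1.1 Known results

M. Colombo, Crippa and Spinolo [8] showed that convergence fails in general, and that it holds if a fixed viscosity is added. The recent stochastic result of Geiss and Gess [13] also needs viscosity. Zumbrun [17] proved inviscid convergence for even kernels as long as the limit is smooth. For $BV$ kernels in several dimensions, (1) is locally well posed, but solutions can blow up [9].

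The known inviscid results that allow shocks concern one-dimensional models with one-sided monotone kernels.

- Exponential kernels were treated in [4, 5].
- For convex kernels and $BV$ data, Colombo, Crippa, Marconi and Spinolo [7] proved strong convergence of $\eta_\varepsilon*u_\varepsilon$ at rate $\sqrt\varepsilon$. See [12] for the convergence of $u_\varepsilon$ itself.
- Coclite, De Nitti and Huang [6] proved strong convergence of $\eta_\varepsilon*u_\varepsilon$ for $L^1\cap L^\infty$ data and nowhere affine $f$. Their kernel is either strictly monotone on a whole half-line, or constant with $V$ affine.
- Keimer and Pflug [14] proved weak-$*$ convergence for all monotone kernels.

These proofs use one-dimensional tools: special total variation bounds, the div-curl lemma, or the Hamilton–Jacobi equation for the primitive. To my knowledge, no inviscid convergence theorem for (1) allowing shocks was known for $d\ge2$.

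### 1.2 Hypotheses

Let $V\in C^2$ and $I=[m,M]$ with $0\le m<M$. The first hypothesis concerns regularity. Every $BV$ kernel satisfies it.

**(H1)** $\|\eta(\cdot+h)-\eta\|_{L^1}\le C|h|\log(1/|h|)$ for $|h|\le1/4$. For every $\xi\in\mathbb R^N$, the distribution $\sigma_\xi=\operatorname{div}(DV(\xi)\eta)$ is a finite measure.

Since $\eta\in L^1$, the measure $\sigma_\xi$ has total mass zero. We can therefore write
$$
\sigma_\xi=\mu_\xi(\mathbb R^d)\,\delta_0-\mu_\xi,\qquad \mu_\xi(\{0\})=0 .
$$
Let $\mathcal W$ be the bounded set of all values $\int\eta\,p$ with $p:\mathbb R^d\to I$ measurable. Let $\Lambda$ be the Lipschitz constant of $\xi\mapsto\mu_\xi$ on $\mathcal W$, in total variation norm. It is finite by Lemma 5 below.

**(H2)** There is a finite measure $\nu\ge0$ such that
$$
\mu_\xi\ge\nu+\Lambda(M-m)\,|\eta(z)|\,dz\qquad\text{for all }\xi\in\mathcal W, \tag{3}
$$
$$
\liminf_{|\omega|\to\infty}\int(1-\cos\omega\cdot z)\,\nu(dz)>0. \tag{4}
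$$

Condition (4) is Cramér's non-lattice condition. It holds, for example, if $\nu$ has a nonzero absolutely continuous part. If $V(\xi)=v_0+\xi$, then $\Lambda=0$, and (3) with $\nu=\mu_\xi$ says only that $\operatorname{div}\eta\le0$ away from the origin.

### 1.3 New results

**Theorem 1 (local limit).** *Let $d\ge1$, assume (H1) and (H2), and let $u_0:\mathbb R^d\to I$ be measurable. Let $u$ be the entropy solution of (2).*

*(a) Problem (1) has a unique global bounded distributional solution $u_\varepsilon$, and it takes values in $I$.*

*(b) $u_\varepsilon\to u$ in $C([0,T];L^1_{\rm loc}(\mathbb R^d))$ for every $T$.*

*(c) If $u_0\in BV(\mathbb R^d)$ and $\int|z|^2|\eta|<\infty$, then for $t\ge\varepsilon$*
$$
\|u_\varepsilon(t)-u(t)\|_{L^1}\le C\,\mathrm{TV}(u_0)\sqrt{\varepsilon t\,\log(2+t/\varepsilon)},
$$
*with $C$ independent of $u_0,\varepsilon,t$. The logarithm can be omitted if $V$ is affine and $\nu\ge c|\eta|\,dz$ for some $c>0$.*

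Set $\eta^0(z)=z|z|^{-d}e^{-|z|}$.

**Theorem 2 (sharpness).** *Assume (H1).*

*(a) Let $s>0$. If $0\le u_0\le s$ always implies $u_\varepsilon\le s$, then $\mu_{s\bar\eta}\ge0$.*

*(b) If $d\ge2$, $\eta\in BV$, and the implication in (a) holds for all $s\in(0,M]$, then $f$ is linear on $[0,M]$.*

*(c) For $\eta=\eta^0$, $V(\xi)=\xi$ and $u_0=\mathbf 1_{B_1}$, the bound of Theorem 1(c) holds without the logarithm, and $\sup_{\varepsilon\le t\le1}\|u_\varepsilon(t)-u(t)\|_{L^1}\ge c\sqrt\varepsilon$ for small $\varepsilon$.*

So for affine $V$, the local limit holds whenever the maximum principle holds and $\mu_\xi$ satisfies (4). Part (b) shows that for $d\ge2$ a maximum principle forces one to leave the $BV$ class of [9]. The examples below do so by a singularity $|z|^{1-d}$, the analogue of the jump of a traffic kernel at the origin.

**Corollary 3.** *Theorem 1 applies in the following cases.*

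*(a) (Visual cones.) Let $d\ge2$, let $I$ be arbitrary, let $V(\xi)=v_0+\xi$, and let*
$$
\eta(z)=\frac z{|z|^d}\,a(|z|)\,g\Big(\frac z{|z|}\Big)\not\equiv0 .
$$
*Here $a\ge0$ is bounded, nonincreasing and integrable on $(0,\infty)$, and $0\le g\in BV(S^{d-1})$. The limit flux is $f(u)=u(v_0+\bar\eta u)$.*

*(b) (Arbitrary fluxes.) Let $W\in C^2(\mathbb R;\mathbb R^d)$ and $\zeta\in C^1_c(\mathbb R^d)$ with $\int\zeta=1$. Consider*
$$
\partial_tu_\varepsilon+\operatorname{div}\Big(u_\varepsilon\big[W(\zeta_\varepsilon*u_\varepsilon)+\lambda\,\eta^0_\varepsilon*u_\varepsilon\big]\Big)=0
$$
*with a fixed $\lambda\ge\lambda_0(W,\zeta,I)$. The limit flux is $f(u)=uW(u)$.*

When $d=2$ and $a,g$ are multiples of indicator functions, (a) is the repulsive crowd model of Cristiani, Piccoli and Tosin [11] with constant desired velocity. Pedestrians are repelled, with strength inversely proportional to distance, by those in their visual sector.

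For the one-dimensional traffic model we need no hypothesis beyond monotonicity.

**Theorem 4 (all monotone traffic kernels).** *Let $\gamma\ge0$ be bounded and nonincreasing on $(0,\infty)$, with $\int\gamma=1$. Let $V$ be Lipschitz and nonincreasing on $[0,1]$, and let $0\le u_0\le1$. Let $u_\varepsilon$ solve*
$$
\partial_tu_\varepsilon+\partial_x(u_\varepsilon V(w_\varepsilon))=0,\qquad w_\varepsilon(t,x)=\int_0^\infty\gamma(z)\,u_\varepsilon(t,x+\varepsilon z)\,dz .
$$
*Then $w_\varepsilon\to u$ in $C([0,T];L^1_{\rm loc})$ for every $T$, where $u$ is the entropy solution with flux $uV(u)$. If moreover $V\in C^1$, $V'<0$, and $-\gamma'$ satisfies (4), then $u_\varepsilon\to u$ in $L^1_{\rm loc}([0,\infty)\times\mathbb R)$.*

For this model, Theorem 4 upgrades the weak convergence in [14] to strong convergence. It also removes the restrictions on kernel, flux and data in [6, 7].

For nonlinear $V$, condition (3) is stronger than the necessary condition in Theorem 2(a), and I do not close that gap. I make no claim about convergence without a maximum principle.

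**Method.** We use no compactness estimate for $u_\varepsilon$. Although (1) is not a monotone evolution, the operator $p\mapsto\operatorname{div}V(\eta_\varepsilon*p)$ has a comparison property. Combined with renormalization, this gives an exact inequality for every Kruzhkov entropy. The dissipation in these inequalities then controls the difference between the nonlocal and local entropy fluxes.

**Notation and standard facts.** Write $b[p]=V(\eta_\varepsilon*p)$ and $q(s,k)=\operatorname{sgn}(s-k)(f(s)-f(k))$. The symbols $\vee,\wedge$ denote maximum and minimum. For Lipschitz $f$ and $I$-valued $u_0$, Kruzhkov's theory [15] gives a unique $I$-valued solution $u\in C([0,\infty);L^1_{\rm loc})$ of (2) with $\partial_t|u-k|+\operatorname{div}q(u,k)\le0$ for all $k$. If $u_0\in BV$, then
$$
\|u(s,\cdot+h)-u(t,\cdot)\|_{L^1}\le C(|h|+|s-t|)\,\mathrm{TV}(u_0). \tag{5}
$$

## 2. Well-posedness

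**Lemma 5.** *Under (H1), $\xi\mapsto\mu_\xi$ is locally Lipschitz in total variation. For $p\in L^\infty$ and a.e. $x$,*
$$
\varepsilon\operatorname{div}b[p](x)=\int\big(p(x)-p(x-\varepsilon z)\big)\,\mu_{\eta_\varepsilon*p(x)}(dz). \tag{6}
$$

*Proof.* By scaling take $\varepsilon=1$. Choose points $\xi_j$ such that the matrices $DV(\xi_j)$ form a basis of the span of all the $DV(\xi)$. Then $DV(\xi)=\sum_jc_j(\xi)DV(\xi_j)$ with $c_j\in C^1$. Hence $\sigma_\xi=\sum_jc_j(\xi)\sigma_{\xi_j}$, which gives the first claim.

For smooth $p$ with bounded derivatives, the chain rule gives $\operatorname{div}b[p]=\sum_jc_j(\eta*p)\,\sigma_{\xi_j}*p$. This is (6). For general $p$, take mollifications $p_n$. Then $\eta*p_n\to\eta*p$ uniformly and $\sigma_{\xi_j}*p_n\to\sigma_{\xi_j}*p$ in $L^1_{\rm loc}$. ∎

For the rest of this section $\varepsilon=1$. The next lemma is essentially classical (cf. [2]).

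**Lemma 6.** *Let $b$ be bounded and continuous on $[0,T]\times\mathbb R^d$, uniformly log-Lipschitz in $x$, with $\operatorname{div}b\in L^\infty$. Let $X$ be its flow of homeomorphisms and $J=\exp\int_0^t\operatorname{div}b(s,X)\,ds$. For $u_0\in L^\infty$, the only bounded solution of $\partial_tu+\operatorname{div}(ub)=0$ is $u(t)\,dx=X(t)_\#(u_0\,dx)$. It satisfies $u(t,X)=u_0/J$, lies in $C([0,T];L^1_{\rm loc})$, and for $\beta\in C^1$*
$$
\partial_t\beta(u)+\operatorname{div}(\beta(u)b)+\big(u\beta'(u)-\beta(u)\big)\operatorname{div}b=0 . \tag{7}
$$

*Proof.* It suffices to treat short time intervals. Let $b^r$ be the mollification of $b$ in $x$ at scale $r$, and let $\ell=\log(1/r)$. Then $|b^r-b|\le Cr\ell$ and $|\nabla b^r|\le C\ell$. By Gronwall's lemma, the flow $X^r$ of $b^r$ satisfies $|X^r-X|\le r^{1-Ct}$, which tends to $0$ for $t<1/C$.

The Jacobians $J^r$ are uniformly bounded above and below. Hence $X(t)_\#dx$ is comparable to $dx$. Approximating $\operatorname{div}b$ by continuous functions then shows that $\operatorname{div}b^r(X^r)\to\operatorname{div}b(X)$ in $L^1_{\rm loc}$. So the identity $\int\psi=\int\psi(X^r)J^r$ passes to the limit.

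It follows that the push-forward has density given by $u(t,X)=u_0/J$, and that
$$
\int\beta(u(t))\,\psi=\int\beta(u_0/J)\,\psi(X)\,J .
$$
Differentiating in $t$ gives (7). The choices $\beta(s)=s$ and $\beta(s)=s^2$ give strong continuity in time.

Now let $u$ be any bounded solution. Test its equation with the solution $\phi^r$ of $\partial_s\phi^r+b^r\cdot\nabla\phi^r=0$, $\phi^r(t)=\psi\in C_c^\infty$. Since $|\nabla\phi^r|\le Cr^{-Ct}$, we get $\int u(t)\psi-\int u_0\,\psi(X^r)=O(\ell r^{1-Ct})$. Letting $r\to0$ proves uniqueness. ∎

**Proposition 7.** *Under (H1), bounded solutions of (1) are unique. If $0\le u_0\le M$, a nonnegative bounded solution exists for a time depending only on $M,\eta,V$.*

*Proof. Existence.* Let $\mathcal K$ be the set of weak-$*$ continuous paths $p:[0,T]\to L^\infty$ such that $0\le p\le2M$ and
$$
\Big|\int(p(t)-p(s))\psi\Big|\le C_1|t-s|\,\|\nabla\psi\|_{L^1}\qquad\text{for all }\psi\in C_c^\infty .
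$$
This set is convex, and it is compact for uniform weak-$*$ convergence. By (H1) and (6), Lemma 6 applies to $b[p]$, with bounds uniform in $p\in\mathcal K$ and independent of $C_1$. For $C_1$ large and $T$ small, the solution of the linear equation with velocity $b[p]$ lies in $\mathcal K$.

If $p_n\to p$ in $\mathcal K$, then $b[p_n]\to b[p]$ pointwise and boundedly. By linear uniqueness the corresponding solutions converge. The Schauder–Tychonoff theorem gives a fixed point.

*Uniqueness.* We use a uniformly local version of the functional in [9]. Let $u_1,u_2$ be bounded solutions with the same datum. They are weak-$*$ continuous in time, so Lemma 6 applies to $b_i=b[u_i]$. For $t\le1$ their flows satisfy $|X_i(t,y)-y|\le A$ for some $A$. Put
$$
Q(t)=\sup_{a\in\mathbb R^d}\int_{B_1(a)}|X_1-X_2|(t,y)\,dy .
$$
The mollified kernel satisfies $\|\eta-\eta^r\|_{L^1}\le Cr\ell$ and $\|\nabla\eta^r\|_{L^1}\le C\ell$. In particular,
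$$
|b_1(X_1)-b_1(X_2)|\le C\ell\,(r+|X_1-X_2|).
$$
The push-forward formula and Fubini's theorem give
$$
\begin{aligned}
\int_{B_1(a)}|b_1-b_2|(X_2)
&\le Cr\ell+C\int_{B_{1+A}(a)}\int\big|\eta^r(x-X_1(y))-\eta^r(x-X_2(y))\big|\,dy\,dx\\
&\le Cr\ell+C\int|\nabla\eta^r(z)|\int_{B_{1+2A}(a-z)}|X_1-X_2|\,dy\,dz\;\le\;C\ell\,(r+Q).
\end{aligned}
$$
Thus $Q(t)\le C\ell\int_0^t(r+Q)$, and so $Q(t)\le r^{1-Ct}$. Let $r\to0$ for $t<1/C$, and iterate in time. ∎

*Proof of Theorem 1(a).* Let $U$ be the local solution and $\tilde U$ its truncation to $I$. Set $G(t)=\|U(t)-\tilde U(t)\|_{L^\infty}$. By Lemma 5,
$$
|\operatorname{div}b[U]-\operatorname{div}b[\tilde U]|\le CG(t).
$$
By (3) and (6), $\operatorname{div}b[\tilde U]\ge0$ where $U\ge M$, and $\operatorname{div}b[\tilde U]\le0$ where $U\le m$. Along a.e. trajectory we have $\frac d{dt}U(t,X)=-U\operatorname{div}b[U]$. Hence $\frac d{dt}\operatorname{dist}(U(t,X),I)\le CG(t)$.

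This gives $G(t)\le C\int_0^tG$, so $G\equiv0$. Iterating Proposition 7 yields a global solution. ∎

## 3. Exact entropy inequalities

In Sections 3–5 we assume (H1) and (H2) and write $U=u_\varepsilon$.

**Lemma 8 (comparison).** *Let $p\le\tilde p$ be $I$-valued. Then a.e. on $\{p=\tilde p\}$,*
$$
\varepsilon\big(\operatorname{div}b[p]-\operatorname{div}b[\tilde p]\big)(x)\ge\int(\tilde p-p)(x-\varepsilon z)\,\nu(dz).
$$

*Proof.* Let $\xi=\eta_\varepsilon*p(x)$ and $\tilde\xi=\eta_\varepsilon*\tilde p(x)$. By (6), the left side equals
$$
\int(\tilde p-p)(x-\varepsilon z)\,\mu_\xi(dz)+\int\big(\tilde p(x)-\tilde p(x-\varepsilon z)\big)(\mu_\xi-\mu_{\tilde\xi})(dz).
$$
The second integral has modulus at most
$$
\Lambda(M-m)|\xi-\tilde\xi|\le\Lambda(M-m)\int(\tilde p-p)(x-\varepsilon z)\,|\eta(z)|\,dz .
$$
Now apply (3). ∎

For $k\in I$ let $\chi=\mathbf 1_{\{U>k\}}$. Suppressing $t$, define
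$$
j_k(x,y)=\chi(x)\,(k-U(y))_++(1-\chi(x))\,(U(y)-k)_+,\qquad D_k(x)=\int j_k(x,x-\varepsilon z)\,\nu(dz).
$$
So $j_k(x,y)=|U(y)-k|$ if the level $k$ separates $U(x)$ from $U(y)$, and $j_k(x,y)=0$ otherwise.

**Proposition 9.** *For every $k\in I$, in the sense of distributions,*
$$
\partial_t(U-k)_++\operatorname{div}\big((U-k)_+\,b[U]+k\,b[U\vee k]\big)\le-\tfrac k\varepsilon D_k, \tag{8}
$$
$$
\partial_t(k-U)_++\operatorname{div}\big((k-U)_+\,b[U]-k\,b[U\wedge k]\big)\le-\tfrac k\varepsilon D_k. \tag{9}
$$

The truncations in these fluxes are modelled on the Crandall–Majda entropy flux for monotone schemes [10].

*Proof.* In (7), approximate $(s-k)_+$ and $(k-s)_+$ by $C^1$ functions whose derivatives converge boundedly to the left derivatives. This gives
$$
\begin{aligned}
\partial_t(U-k)_++\operatorname{div}((U-k)_+b[U])&=-k\chi\operatorname{div}b[U],\\
\partial_t(k-U)_++\operatorname{div}((k-U)_+b[U])&=k(1-\chi)\operatorname{div}b[U].
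\end{aligned}
$$
Note that $\operatorname{div}b[k]=0$. Apply Lemma 8 to the pair $(U,U\vee k)$ on $\{U>k\}$, and to $(k,U\vee k)$ on $\{U\le k\}$. The result is
$$
\chi\operatorname{div}b[U]-\operatorname{div}b[U\vee k]\ge D_k/\varepsilon .
$$
Apply it to $(U\wedge k,k)$ on $\{U>k\}$, and to $(U\wedge k,U)$ on $\{U\le k\}$. The result is
$$
\operatorname{div}b[U\wedge k]-(1-\chi)\operatorname{div}b[U]\ge D_k/\varepsilon .
$$
Since $k\ge0$, both claims follow. ∎

Set $\mathcal R[p]=b[p]-v(p)$. The local entropy flux satisfies
$$
q(s,k)=|s-k|\,v(s)+k\big(v(s\vee k)-v(s\wedge k)\big).
$$
Adding (8) and (9) therefore gives
$$
\partial_t|U-k|+\operatorname{div}\big(q(U,k)+E_k\big)\le0, \tag{10}
$$
where
$$
E_k=|U-k|\,\mathcal R[U]+k\big(\mathcal R[U\vee k]-\mathcal R[U\wedge k]\big). \tag{11}
$$
Write $\Delta_zg=g(\cdot-\varepsilon z)-g$. We have $|\mathcal R[p]|\le C\int|\eta(z)||\Delta_zp|\,dz$, and truncation does not increase differences. Hence
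$$
\sup_{k\in I}|E_k|\le C\int|\eta(z)|\,|\Delta_zU|\,dz. \tag{12}
$$

## 4. Dissipation controls oscillation

Let $\delta\ge\varepsilon$ and $\kappa=\varepsilon/\delta$. The dissipation sees only increments in the support of $\nu$. The next lemma passes to all increments.

**Lemma 10.** *If $\nu$ satisfies (4), then for $g\in L^\infty$ and all $x_0,z$,*
$$
\int_{B_\delta(x_0)}|\Delta_zg|^2\le C(1+|z|^2)\Big(\int_{B_{2\delta}(x_0)}\int|\Delta_yg|^2\,\nu(dy)\,dx+\kappa^2\delta^d\|g\|_{L^\infty}^2\Big).
$$

*Proof.* Restricting $\nu$ to a large ball preserves (4), so we may assume that $\nu$ has compact support. The function $\psi(\omega)=\int(1-\cos\omega\cdot y)\,\nu(dy)$ satisfies $\psi(n\omega)\le n^2\psi(\omega)$ for $n\in\mathbb N$. With (4), this gives $\psi(\omega)\ge c\min(1,|\omega|^2)$. By Plancherel's theorem,
$$
\|\Delta_zG\|_{L^2}^2\le C(1+|z|^2)\int\|\Delta_yG\|_{L^2}^2\,\nu(dy)\qquad\text{for }G\in L^2 .
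$$
Take $G=\phi g$, where $\phi$ is a standard cutoff between $B_\delta(x_0)$ and $B_{2\delta}(x_0)$. To conclude, use on both sides the bound
$$
\|\Delta_y(\phi g)-\phi\Delta_yg\|_{L^2}^2\le C|y|^2\kappa^2\delta^d\|g\|_{L^\infty}^2 .
$$
∎

Define a norm, invariant under translations in $x$, by
$$
\langle h\rangle_\delta=\sup_{t_0\ge0,\;x_0}\ \delta^{-d-1}\int_{t_0}^{t_0+\delta}\int_{B_\delta(x_0)}|h|\,dx\,dt .
$$

**Proposition 11.** *Uniformly in $k\in I\setminus\{0\}$ and $z\in\mathbb R^d$,*
$$
\langle D_k\rangle_\delta\le C\kappa, \tag{13}
$$
$$
\langle|\Delta_zU|^2\rangle_\delta\le C(1+|z|^2)\,\kappa, \tag{14}
$$
$$
\langle j_k(x,x-\varepsilon z)\rangle_\delta\le C(1+|z|^2)\,\kappa\log(2/\kappa). \tag{15}
$$

*Proof.* Divide (9) by $k$. Since $U\ge0$, we have $(k-U)_+/k\le1$. The resulting density and flux are therefore bounded independently of $k$ and $\varepsilon$, even near vacuum. Testing on $[t_0,t_0+\delta]$ with the cutoff $\phi$ gives (13).

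For $0<a\le M$, let $g_a$ be the truncation of $U-k$ to $[-a,a]$. Every level $l$ strictly between $k+g_a(x)$ and $k+g_a(y)$ separates $U(x)$ from $U(y)$. For such $l$ we have $j_l(x,y)\ge|k+g_a(y)-l|$. Hence
$$
\tfrac12|g_a(x)-g_a(y)|^2\le\int_{I\cap[k-a,k+a]}j_l(x,y)\,dl .
$$
Combining this with (13) and Lemma 10 gives
$$
\langle|\Delta_zg_a|^2\rangle_\delta\le C(1+|z|^2)\,a\kappa . \tag{16}
$$
The case $a=M$ is (14).

Finally, $|g_a(x)-g_a(y)|\ge a$ whenever $a\le j_k(x,y)$. Therefore
$$
j_k(x,y)\le M\kappa+\int_{M\kappa}^M|g_a(x)-g_a(y)|^2\,\frac{da}{a^2},
$$
and (16) gives (15). ∎

## 5. Convergence and rate

We use Kuznetsov's form of the doubling of variables [16]; see also [3]. Let $L$ be the Lipschitz constant of $f$ on $I$. Let $\rho\ge0$ be smooth, with integral one and compact support in $(0,1)\times B_1$, and set $\rho_\delta=\delta^{-d-1}\rho(\cdot/\delta)$. Let
$$
\theta(s,y)=\min\{1,(R-|y|-Ls)_+\}.
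$$

**Lemma 12.** *Let $f$ be Lipschitz. Let $U\in C([0,\infty);L^1_{\rm loc})$ be any $I$-valued function satisfying (10) for all $k\in I$, with $E_k(t,x)$ bounded, measurable, and continuous in $k$. Define*
$$
\Phi(t)=\iiint\theta(s,y)\,\rho_\delta(s-t,y-x)\,|U(t,x)-u(s,y)|\,dx\,dy\,ds,
$$
$$
F(s,y,k)=\int_0^T\!\!\int\rho_\delta(s-t,y-x)\,E_k(t,x)\,dx\,dt .
$$
*Then*
$$
\Phi(T)\le\Phi(0)-\iint\theta\,(\operatorname{div}_yF)(s,y,u(s,y))\,dy\,ds. \tag{17}
$$
*Consequently, suppose a family of such functions has $U(0)\to u_0$ in $L^1_{\rm loc}$ and $\sup_k|E_k|\to0$ in $L^1_{\rm loc}([0,\infty)\times\mathbb R^d)$. Then $U\to u$ in $C([0,T];L^1_{\rm loc})$ for every $T$.*

*Proof.* Test (10) on $[0,T]$ with $\rho_\delta(s-t,y-x)$ and $k=u(s,y)$. Multiply by $\theta$ and integrate in $(s,y)$. This gives (17) with the additional term
$$
-\int_0^T\!\!\iiint\theta\,\big(|U-u|\,\partial_s\rho_\delta+q(U,u)\cdot\nabla_y\rho_\delta\big)
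$$
on the right. Use the entropy inequality for $u$, with $k=U(t,x)$ and test function $\theta\rho_\delta$. It bounds this term by the integral of $\rho_\delta\,(|U-u|\partial_s\theta+q(U,u)\cdot\nabla\theta)$. That integrand is nonpositive, because $\partial_s\theta+L|\nabla\theta|\le0$. This proves (17).

For the consequence, fix $R$ and $\delta$. The last term in (17) tends to zero along the family. Since $u\in C([0,\infty);L^1_{\rm loc})$, replacing $u(s,y)$ by $u(t,x)$ in $\Phi$ makes an error that vanishes as $\delta\to0$, independently of $U$. Both statements are uniform on bounded time intervals. Pass to the limit along the family, and then let $\delta\to0$. Since $R$ is arbitrary, the claim follows. ∎

*Proof of Theorem 1(b).* By (12), and by (14) with $\delta=1$,
$$
\big\langle\sup_k|E_k|\big\rangle_1\le C\int|\eta(z)|\min\{1,(1+|z|)\sqrt\varepsilon\}\,dz\longrightarrow0 .
$$
Lemma 12 now applies. ∎

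*Proof of Theorem 1(c).* **Step 1: reduction to a Lipschitz bound in $k$.** Here $u_0\in L^1$, and mass is conserved. By (12), $\sup_k|E_k|$ is integrable on $[0,T]\times\mathbb R^d$. We may therefore let $R\to\infty$ in (17).

Let $K$ be the Lipschitz constant of $F$ in $k$. For each $s$ and $i$,
$$
\int\big[F_i(y+he_i,u(y))-F_i(y,u(y))\big]dy=\int\big[F_i(y,u(y-he_i))-F_i(y,u(y))\big]dy .
$$
By (5), the right side has modulus at most $CK|h|\,\mathrm{TV}(u_0)$. Divide by $h$ and let $h\to0$. Since $F=0$ unless $0<s<T+\delta$, (17) and (5) give
$$
\|U(T)-u(T)\|_{L^1}\le C\,\mathrm{TV}(u_0)\,\big(\delta+(T+\delta)K\big). \tag{18}
$$

**Step 2: the bound on $K$.** The map $k\mapsto E_k(t,x)$ is Lipschitz. Put $S=1-2\chi$ and $A=DV(k\bar\eta)$, so that $v'(k)=A\bar\eta$. Differentiating (11) gives, for a.e. $k$,
$$
\partial_kE_k=G_1+kG_2+kA\,(\eta_\varepsilon*S-\bar\eta S),
$$
where
$$
\begin{aligned}
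G_1&=S\,\mathcal R[U]+\mathcal R[U\vee k]-\mathcal R[U\wedge k],\\
G_2&=\big(DV(\eta_\varepsilon*(U\vee k))-A\big)\,\eta_\varepsilon*(1-\chi)-\big(DV(\eta_\varepsilon*(U\wedge k))-A\big)\,\eta_\varepsilon*\chi .
\end{aligned}
$$
The last term of $\partial_kE_k$ contributes at most $C\kappa\int|z||\eta|$ to $K$. To see this, move the convolution onto $\rho_\delta$.

Next, we have
$$
G_1=\begin{cases}(b[U\vee k]-b[U])+(b[k]-b[U\wedge k])&\text{where }\chi=1,\\ (b[U]-b[U\wedge k])+(b[U\vee k]-b[k])&\text{where }\chi=0.\end{cases}
$$
In the first line the arguments in each bracket differ by $(k-U)_+$. In the second they differ by $(U-k)_+$. Therefore
$$
|G_1(x)|\le C\int|\eta(z)|\,j_k(x,x-\varepsilon z)\,dz .
$$

Since $V\in C^2$, the two matrix differences in $G_2$ are bounded by $C|\eta_\varepsilon|*(U-k)_+$ and $C|\eta_\varepsilon|*(k-U)_+$ respectively. Therefore
$$
|G_2(x)|\le C\iint|\eta(z)|\,|\eta(z')|\,j_k(x-\varepsilon z',x-\varepsilon z)\,dz\,dz' .
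$$
By (15), translation invariance and the second moment of $\eta$, we obtain $K\le C\kappa\log(2/\kappa)$. For $T\ge\varepsilon$, choose $\delta=\sqrt{\varepsilon T\log(2+T/\varepsilon)}\ge\varepsilon$ in (18). This gives the stated rate.

If $V$ is affine, then $G_2=0$. If also $\nu\ge c|\eta|\,dz$, then $|G_1|\le CD_k$. In that case (13) gives $K\le C\kappa$, and we take $\delta=\sqrt{\varepsilon T}$. ∎

## 6. Examples and sharpness

*Proof of Corollary 3.* (a) In polar coordinates, for $r\le1/4$,
$$
\|\eta\mathbf 1_{B_r}\|_{L^1}\le Cr,\qquad \mathrm{TV}(\eta\mathbf 1_{\mathbb R^d\setminus B_r})\le C+C\int_r^\infty\frac{a(s)}s\,ds\le C\log(1/r).
$$
Taking $r=|h|$ gives the first part of (H1).

Let $\alpha=-a'$, a finite nonnegative measure on $(0,\infty)$. For a test function $\phi$,
$$
-\int\eta\cdot\nabla\phi=-\int_{S^{d-1}}\!g(\vartheta)\int_0^\infty a(r)\,\partial_r\phi(r\vartheta)\,dr\,d\vartheta=\iint\big(\phi(0)-\phi(r\vartheta)\big)\,\alpha(dr)\,g(\vartheta)\,d\vartheta .
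$$
So $\mu_\xi=\alpha(dr)\,g(\vartheta)\,d\vartheta\ge0$ and $\Lambda=0$. Take $\nu=\mu_\xi$.

For $d\ge2$, the Fourier transform of $g\,d\vartheta$ vanishes at infinity. This follows from stationary phase for smooth $g$, and by density in general. By dominated convergence $\hat\nu$ also vanishes at infinity, which gives (4).

(b) The computation above, which is valid for all $d\ge1$, shows that the measure associated with $\eta^0$ is $|\eta^0|\,dz$. Take $\eta=(\zeta,\eta^0)$ and $V(\xi_0,\xi')=W(\xi_0)+\lambda\xi'$. Then (H1) holds, and
$$
\mu_\xi=\big(\lambda|\eta^0|-W'(\xi_0)\cdot\nabla\zeta\big)\,dz .
$$
Here $\mathcal W$ and $\Lambda$ do not depend on $\lambda$, and $|\eta|+|\nabla\zeta|\le C|\eta^0|$. So for large $\lambda$, (H2) holds with $\nu=|\eta^0|\,dz$. Finally, $\eta^0$ is odd, so $v=W$. ∎

*Proof of Theorem 2.* (a) By scaling take $\varepsilon=1$. Suppose $\mu_{s\bar\eta}$ is not nonnegative. Choose $0\le\phi\in C_c^\infty(\mathbb R^d\setminus\{0\})$ with $\int\phi(-z)\,\mu_{s\bar\eta}(dz)<0$. Let $u_0=s-\tau\phi$ with $\tau>0$ small. In a small ball around the origin we have $u_0=s$ and, by Lemma 5,
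$$
\operatorname{div}b[u_0](x)=\tau\int\phi(x-z)\,\mu_{\eta*u_0(x)}(dz)<0 .
$$
Let $U$ be the solution from Proposition 7. Let $\psi\ge0$ be a nonzero test function supported in that ball. Then
$$
\frac d{dt}\Big|_{t=0}\int\psi\,U=-s\int\psi\operatorname{div}b[u_0]>0 .
$$
So $U$ exceeds $s$ at small positive times, a contradiction.

(b) For $d\ge2$, the derivative of a $BV$ function has no atoms. Thus $\mu_{s\bar\eta}$ has total mass zero, and by (a) it vanishes. So $DV(s\bar\eta)\eta$ is an integrable divergence-free field. Such a field has zero integral, because its Fourier transform is continuous and orthogonal to the frequency. Hence $v'(s)=0$ for all $s\in(0,M]$.

(c) Here we can take $\nu=|\eta^0|\,dz$, so the bound without the logarithm holds. Also $f=0$, so $u(t)=u_0$.

Let $\phi(x)=\varphi((|x|-1)/\sqrt\varepsilon)$, with $\varphi\in C_c^\infty(-1,1)$ and $\varphi'(0)=1$. Since $\eta^0$ is odd,
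$$
\mathcal A(p):=\int p\,\nabla\phi\cdot(\eta^0_\varepsilon*p)=\tfrac12\iint p(x)p(y)\,\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot\eta^0_\varepsilon(x-y)\,dx\,dy .
$$
As $|D^2\phi|\le C/\varepsilon$, we get $|\mathcal A(p)-\mathcal A(u_0)|\le C\|p-u_0\|_{L^1}$ for $0\le p\le1$.

At $|x|=1-\varepsilon s$ with $s>0$, the radial component of $\eta^0_\varepsilon*u_0$ is bounded by $Ce^{-s}$. As $\varepsilon\to0$ it converges to $h(s)=\int_{\{z_1>s\}}\eta^0_1\,dz>0$. By dominated convergence,
$$
\mathcal A(u_0)/\sqrt\varepsilon\to|S^{d-1}|\int_0^\infty h>0 .
$$
The identity $\int\phi\,(u_\varepsilon(1)-u_0)=\int_0^1\mathcal A(u_\varepsilon(t))\,dt$ now yields
$$
c\sqrt\varepsilon\le\|u_\varepsilon(1)-u_0\|_{L^1}+\int_0^1\|u_\varepsilon(t)-u_0\|_{L^1}\,dt .
$$
The times $t\le\varepsilon$ contribute only $O(\varepsilon)$, and the claim follows. ∎

## 7. Proof of Theorem 4

Under the assumptions of the theorem there is a unique global bounded solution, and $0\le u_\varepsilon\le1$ ([7, Proposition 2.1]; see also [14, Theorem 2.2]).

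In this section $L>0$ is a Lipschitz constant for $V$, and $\mu=-\gamma'$ on $(0,\infty)$. Put $\Gamma h(x)=\int_0^\infty\gamma(z)h(x+\varepsilon z)\,dz$. For bounded $h$,
$$
\varepsilon\,\partial_x\Gamma h=\int\big(h(x+\varepsilon z)-h(x)\big)\,\mu(dz). \tag{19}
$$
Given $0\le p\le1$, write $w=\Gamma p$ and $W=V(w)$, and define
$$
\Omega[p](x)=\int\gamma(z)\,|W(x+\varepsilon z)-W(x)|\,dz,
$$
$$
\mathcal D[p](x)=\int p(x+\varepsilon z)\,|W(x+\varepsilon z)-W(x)|^2\,\mu(dz).
$$

**Step 1: entropy balance.** This step is the Kruzhkov-entropy form of a computation in [6, 7]. Take $p=u_\varepsilon$ and $h=p\,(W-V(k))$. The function $w$ is Lipschitz in $(t,x)$ and solves
$$
\partial_tw+V(k)\partial_xw+\partial_x\Gamma h=0 .
$$
Let $S=1$ on $\{w>k\}$ and $S=-1$ elsewhere. Since $V$ is nonincreasing, $Sh=-|h|$. Multiplying by $S$ and using (19) gives
$$
\partial_t|w-k|+\partial_x\big(V(k)|w-k|-\Gamma|h|\big)=-\frac2\varepsilon\int|h(x+\varepsilon z)|\,\mathbf 1_{\{S(x)\ne S(x+\varepsilon z)\}}\,\mu(dz). \tag{20}
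$$
We have $q(w,k)=V(k)|w-k|-w|W-V(k)|$. So $w$ satisfies (10) with
$$
E_k=w|W-V(k)|-\Gamma|h|,\qquad |E_k|\le\Omega[u_\varepsilon].
$$

For any $a,a'\in[0,1]$, the integral of $|V(a')-V(k)|$ over the levels $k$ between $a$ and $a'$ is at least $|V(a')-V(a)|^2/(2L)$. Test (20) with a cutoff and integrate in $k$. This gives
$$
\mathcal D[u_\varepsilon]=O(\varepsilon)\quad\text{in }L^1_{\rm loc}([0,\infty)\times\mathbb R). \tag{21}
$$
By Lemma 12, it remains to show that $\Omega[u_\varepsilon]\to0$. The difficulty is that $\mathcal D$ degenerates at vacuum and that $\mu$ may be a single atom.

**Step 2: rigidity.** In this step $\varepsilon=1$. We claim that for every $\alpha>0$ there are $\ell>0$ and $n\in\mathbb N$ such that
$$
\frac1\ell\int_0^\ell\Omega[p]\le\alpha+n\int_{-n}^n\mathcal D[p]\qquad\text{for all }0\le p\le1. \tag{22}
$$

Suppose first that $\mathcal D[p]=0$ a.e. on $\mathbb R$. For $\mu$-a.e. $z$, the Lipschitz function $W(\cdot+z)-W$ vanishes a.e. on $\{p(\cdot+z)>0\}$. Its derivative then also vanishes a.e. on that set. In other words, $p(x+z)W'(x)=(pW')(x+z)$ a.e. By (19),
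$$
W'w'=\big(\Gamma(pW')\big)' .
$$
The function $\Gamma(pW')$ is bounded by $L\mu((0,\infty))$, and $|W'|^2\le-L\,W'w'$. Hence $\int_{\mathbb R}|W'|^2\le C_0$, with $C_0$ independent of $p$. It follows that
$$
\frac1\ell\int_0^\ell\Omega[p]\le\int\gamma(z)\min\{L,z\sqrt{C_0/\ell}\}\,dz .
$$
Fix $\ell$ so large that the right side is less than $\alpha$.

Suppose now that, with this $\ell$, (22) fails for every $n$, with counterexamples $p_n$. Along a subsequence $p_n\to p$ weakly-$*$. The functions $W_n$ are uniformly Lipschitz, so they converge locally uniformly to $W$. Thus the integrals of $\Omega[p_n]$ and $\mathcal D[p_n]$ over bounded intervals converge to those of $\Omega[p]$ and $\mathcal D[p]$.

Since $\Omega\le L$, we have $\int_{-n}^n\mathcal D[p_n]\le L/n$, so $\mathcal D[p]=0$. On the other hand $\ell^{-1}\int_0^\ell\Omega[p]\ge\alpha$. This contradicts the choice of $\ell$ and proves (22).

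**Step 3: convergence of $w_\varepsilon$.** Apply (22) to $p=u_\varepsilon(t,x+\varepsilon\,\cdot)$, and integrate over $[0,T]\times[-R-1,R+1]$. By (21),
$$
\limsup_{\varepsilon\to0}\int_0^T\!\!\int_{-R}^R\Omega[u_\varepsilon]\le2T(R+1)\alpha .
$$
Since $\alpha$ is arbitrary, $\Omega[u_\varepsilon]\to0$ in $L^1_{\rm loc}$. Also $w_\varepsilon(0)\to u_0$ in $L^1_{\rm loc}$. Lemma 12 gives $w_\varepsilon\to u$ in $C([0,T];L^1_{\rm loc})$.

**Step 4: convergence of $u_\varepsilon$.** Assume the additional hypotheses. By (19), the functions $H_\varepsilon=\varepsilon u_\varepsilon^2\,\partial_xw_\varepsilon$ are uniformly bounded. By (7) with $\beta(s)=s^2$,
$$
V'(w_\varepsilon)H_\varepsilon=-\varepsilon\big[\partial_tu_\varepsilon^2+\partial_x(u_\varepsilon^2V(w_\varepsilon))\big]\to0\quad\text{weakly-}*.
$$
The factor $1/V'(w_\varepsilon)$ is bounded and converges strongly by Step 3. So $H_\varepsilon\to0$ weakly-$*$.

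Now use (19) together with the identity
$$
3a^2(c-a)=c^3-a^3-(c-a)^2(c+2a),\qquad a=u_\varepsilon(x),\quad c=u_\varepsilon(x+\varepsilon z).
$$
The term $\int(c^3-a^3)\,\mu(dz)$ tends to zero weakly-$*$, and $c+2a\ge|c-a|$. Therefore
$$
\int|u_\varepsilon(x+\varepsilon z)-u_\varepsilon(x)|^3\,\mu(dz)\to0\quad\text{in }L^1_{\rm loc}.
$$
By Hölder's inequality and Lemma 10, applied to the reflection of $\mu$ with $\delta=1$, we get $u_\varepsilon(\cdot+\varepsilon z)-u_\varepsilon\to0$ in $L^2_{\rm loc}$ for every $z$. Integrating against $\gamma$ gives $w_\varepsilon-u_\varepsilon\to0$ in $L^1_{\rm loc}$. ∎
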